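\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{MainTh}{Theorem}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}

\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Conj}{Conjecture}
\newtheorem*{Not}{Notation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{On Lang's conjectures for varieties with nef cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

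\begin{abstract}
The Green--Griffiths--Lang conjecture and Lang's characterization of hyperbolicity are shown to hold, in every dimension, for projective manifolds with nef cotangent bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An entire curve in a complex projective variety is a non constant holomorphic map from $\CC$ to it. Two conjectures predict that entire curves are governed by the canonical bundle \cite{GG,Lang}.

\begin{Conj}\label{GGL}
(Green--Griffiths--Lang). The entire curves of a projective variety of general type are all contained in one proper algebraic subset.
\end{Conj}

\begin{Conj}\label{Lang}
(Lang). A projective variety is Kobayashi hyperbolic if and only if all its subvarieties, itself included, are of general type.
\end{Conj}

For subvarieties of abelian varieties these statements follow from the work of Bloch, Ochiai and Kawamata \cite{Kaw}. Conjecture \ref{GGL} was proved for surfaces with $c_1^2>c_2$ by McQuillan \cite{McQ}, and very recently for all surfaces by Guo, Hou and Xie \cite{GHX}. In higher dimension it is open. Demailly showed that entire curves always satisfy algebraic differential equations \cite{Dem11}, and the conjecture is known under various assumptions on the fundamental group or the universal cover \cite{CDY,BDET}. The ``only if'' part of Conjecture \ref{Lang} is a recent theorem of Qin and Tian \cite{QT}.

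A manifold with ample cotangent bundle is hyperbolic \cite{Kob}. This paper treats the limit case where the cotangent bundle is only \emph{nef}. This class contains the submanifolds of abelian varieties and the projective manifolds with a K\"ahler metric of non positive bisectional curvature, and it is stable under products and submanifolds. Its members of general type may contain entire curves. Jet differentials alone cannot locate these curves: on a product of curves, or on a compact quotient of a polydisc, the Green--Griffiths locus is the whole variety \cite{DR}. Besides \cite{Kaw}, the closest earlier result is \cite{NPC}, where compact K\"ahler manifolds of general type with non positive Riemannian sectional curvature are shown to be hyperbolic. We need neither a metric nor any section of a symmetric power of the cotangent bundle.

\begin{MainTh}\label{T1}
Let $X$ be a smooth projective variety of general type such that $\Omega_X$ is nef. Then a proper algebraic subset of $X$ contains every entire curve.
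\end{MainTh}

This is the case $Y=X$ of a statement that allows singularities.

\begin{MainTh}\label{T2}
Let $X$ be a smooth projective variety such that $\Omega_X$ is nef, and let $Y\subset X$ be a subvariety of general type. Then the union of the entire curves of $Y$ is not Zariski dense in $Y$.
\end{MainTh}

The open implication of Conjecture \ref{Lang} follows for this class.

\begin{MainTh}\label{T3}
Let $X$ be a smooth projective variety such that $\Omega_X$ is nef. If all its subvarieties are of general type, then $X$ is Kobayashi hyperbolic.
\end{MainTh}

The general plan is the one used for surfaces by McQuillan \cite{McQ} and Brunella \cite{Bru}. One finds a foliation tangent to the curves, and bounds separately the degrees of its cotangent and conormal bundles along them. Here the foliation lives on a variety of jets and may have any rank and codimension (Section \ref{sec3}). Its conormal bundle carries Bott's connection \cite{Bott}, and the difficulty is to control this connection near the singularities without resolving them. In Section \ref{sec4} we show that nefness forces it to have logarithmic growth. The tools are Nakamaye's theorem on base loci, a Jordan decomposition in the style of Poincar\'e--Dulac and of the theory of $p$-adic differential equations \cite{Ked}, and a theorem of Scanlon on valued differential fields \cite{Sca}.

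\section{Preliminaries}

Throughout, $X$ is smooth and projective, $\Omega_X$ is nef, and $A_X$ is an ample line bundle on $X$. We write $\PP(V)$ for the bundle of lines in $V$. Line bundles are often written additively, and pull-backs are omitted from the notation.

\subsection{The Semple tower}
We follow \cite[\S\S 5--6]{Dem97}. Put $(X_0,V_0)=(X,T_X)$ and $X_j=\PP(V_{j-1})$. Let $V_j\subset T_{X_j}$ be the inverse image of the tautological line bundle, and let $u_j=\cO_{X_j}(1)$. There is an exact sequence
\[
0\to u_j\to V_j^*\to\Omega_{X_j/X_{j-1}}\to0 .
\]
For $j\geq2$, the natural map $u_{j-1}\to u_j$ vanishes along a divisor $D_j\subset X_j$. An entire curve $f$ has lifts $f_{[j]}:\CC\to X_j$, tangent to $V_j$ and not contained in $D_j$. Define
\[
L_0=0,\qquad M_j=u_j+L_{j-1},\qquad L_j=2M_j+L_{j-1}.
\]
The bundle $\Omega_{X_j/X_{j-1}}(2u_j)$ is a quotient of $\bigwedge^2V_{j-1}^*$. By induction, $M_j$, $L_j$, $V_j^*\otimes L_j$ and $\Omega_{X_j}\otimes L_j$ are therefore nef, and $A_X+L_j$ is ample.

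\subsection{Four known theorems}

\begin{Th}[\cite{Nak}, \cite{Bir}]\label{nakamaye}
Let $L$ be nef and $A$ ample on a projective scheme over a field. For $m$ large, the stable base locus of $mL-A$ is a finite union of subvarieties on which $L$ is not big.
\end{Th}

\begin{Th}[\cite{Langer}, Theorem 5.2]\label{langer}
Let $B_1,\dots,B_{n-1}$ be nef divisors on a smooth projective $n$-fold in characteristic zero, with $B_1$ base point free and $B_1^2B_2\cdots B_{n-1}>0$. Let $E$ be a torsion free sheaf, stable for $B_1\cdots B_{n-1}$. For $a$ large, the restriction of $E$ to a general member of $|aB_1|$ is stable for $B_2\cdots B_{n-1}$.
\end{Th}

\begin{Th}[\cite{Sei}; \cite{GKK}, Corollary 4.7]\label{lift}
A regular vector field on a complex variety lifts to its normalization, and to the functorial resolution of the normalization.
\end{Th}

A \emph{monotone field} is a field $\cK\supset\CC$ with a valuation $|\cdot|$ of any rank and a derivation $D$, both trivial on $\CC$, such that $|Da|\leq|a|$ for all $a$. Let $\Bbbk\supset\CC$ be a differentially closed field in which $\CC$ consists of constants. Then the Hahn field $\Bbbk((t^{\mathbb R}))$, with $D$ acting on the coefficients, is monotone, complete and of rank one.

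\begin{Th}[\cite{Sca}, Theorem 7.1]\label{scanlon}
The theory of valued differential fields of residue characteristic zero with $|Da|\leq|a|$ has a model completion, of which $\Bbbk((t^{\mathbb R}))$ is a model. In particular, consider a finite system of algebraic differential equations, inequations and valuative inequalities, with complex coefficients. If it has a solution in some monotone field, then it has one in $\Bbbk((t^{\mathbb R}))$.
\end{Th}

\subsection{Heights of entire curves}

\begin{Not}
From now on, $Y\subset X$ is a subvariety in which the entire curves are Zariski dense. We fix an ultrafilter on the set of these curves such that no proper algebraic subset of $Y$ contains almost all of them. We let $Z_j\subset X_j$ be the smallest algebraic subset containing $f_{[j]}(\CC)$ for almost all $f$.
\end{Not}

The $Z_j$ are irreducible, $Z_0=Y$, and $Z_{j+1}$ maps onto $Z_j$. Put $K=\bigcup_j\CC(Z_j)$. A \emph{model} of $Z_j$ is a projective variety with a birational morphism to $Z_j$. Almost all curves lift to any given model, and we still write $f$ for the lift.

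Fix a smooth function $0\leq\rho\leq1$, equal to $0$ for $|z|\leq1$ and to $1$ for $|z|\geq2$. For a hermitian line bundle $L$ on a model, set
\[
\chi_r=\rho\,\Big(\log^+\frac r{|z|}\Big)^2,\qquad T_f(r,L)=\int\chi_r\,f^*c_1(L),\qquad T_f(r)=T_f(r,A_X).
\]
Since $\Omega_X$ is nef, $X$ has no rational curve. So $f$ has infinite area, and $\log^2r=o(T_f(r))$. For a quantity $a(f,r)$, let $\langle a\rangle$ be the limit of $a/T_f(r)$, taken first along a fixed ultrafilter $r\to\infty$ and then along the ultrafilter of curves. The \emph{height} of $L$ is $h(L)=\langle T_f(r,L)\rangle$. Thus $h(A_X)=1$.

\begin{Lemma}\label{height}\
\begin{enumerate}
\item The height is finite, additive, independent of the metric, and non negative on pseudoeffective classes. Moreover $h(L_j)=0$.
\item Let $E$ be an effective divisor on a smooth model with $h(E)=0$. Put $g=-\log\|s_E\circ f\|^2$, where $\|s_E\|\leq1$. Then
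\[
\Big\langle\sum_a\chi_r(a)\ord_af^*E\Big\rangle=\Big\langle\int|\nabla\chi_r|\,\big(\|f'\|+|\nabla g|\big)\Big\rangle=0 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mu_r$ be the measure with density $1/(2\pi|z|^2)$ on $2\leq|z|\leq r$. Then $dd^c\chi_r-\mu_r$ is supported on $1\leq|z|\leq2$, where its density is $O(\log^2r)$. This gives independence of the metric. For any effective divisor $E$ not containing $f(\CC)$, it also gives
\begin{equation}\label{fmt}
T_f(r,E)=\sum_a\chi_r(a)\ord_af^*E+\int g\,d\mu_r+O(\log^2r).
\end{equation}

(1) We use McQuillan's tautological inequality. Assume inductively that $T_f(r,L_{j-1})\leq o(T_f(r))$. The derivative $f_{[j-1]}'$ is a section of $-u_j$. Hence, by concavity of the logarithm,
\begin{align*}
T_f(r,u_j)&\leq\int\log\big(\chi_r|z|^2\|f_{[j-1]}'\|^2\big)\,d\mu_r+O(\log^2r)\\
&\leq O\big(\log r\,\log T_f(r)+\log^2r\big)=o(T_f(r)).
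\end{align*}
So $h(L_j)\leq0$. The class $A_X+L_j$ is big on every model of $Z_j$. By \eqref{fmt}, $h$ is then finite, and non negative on effective classes, hence on pseudoeffective ones. As $L_j$ is nef, $h(L_j)=0$.

(2) By \eqref{fmt}, both the sum and $\int g\,d\mu_r$ have limit zero. The Cauchy--Schwarz inequality gives
\[
\int|\nabla\chi_r|\,\|f'\|=O\big(\sqrt{T_f(r)\log r}+\log^2r\big).
\]
Finally, on a disc $\Delta$ of radius $s$ one has the elliptic estimate
\[
\int_\Delta|\nabla g|\leq Cs\int_{2\Delta}|dd^cg|+Cs^{-1}\int_{2\Delta}|g| .
\]
Apply it to $\rho g$ in the coordinate $\log z$, with $s=\varepsilon\log(r/|z|)$ at the center $z$. Integrating over the centers with the weight $s^{-2}\log(r/|z|)$, we get
\[
\int|\nabla\chi_r||\nabla g|\leq C\varepsilon\int\chi_r|dd^cg|+C\varepsilon^{-1}\int g\,d\mu_r+O_\varepsilon(\log^2r).
\]
Since $\langle\int\chi_r|dd^cg|\rangle$ is finite, it remains to let $\varepsilon\to0$.
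\end{proof}

\section{A foliation tangent to the entire curves}\label{sec3}

Let $r_j=\dim Z_{j+1}-\dim Z_j$, and let $\cV_j=V_j\cap T_{Z_j}$ at the generic point of $Z_j$. Then $Z_{j+1}$ lies in the closure of $\PP(\cV_j)$, and $\cV_j$ has rank at most $r_{j-1}+1$. So $r_j\leq r_{j-1}$, and in case of equality $Z_{j+1}$ is the closure of $\PP(\cV_j)$.

Let $\nu_j$ be the numerical dimension of $L_j$ on $Z_j$. Since $M_{j+1}$ is nef and relatively ample, $\nu_{j+1}\geq\nu_j+r_j$. Hence $c_j=\dim Z_j-\nu_j$ is non increasing. It is positive, because $h(L_j)=0$ and $h(A_X)=1$ prevent $L_j$ from being big on $Z_j$.

\begin{Not}
We fix $k\geq1$ such that $r_j$ and $c_j$ are constant for $j\geq k-1$, and an ample line bundle $A$ on $Z_k$. We write
\[
N=L_k,\qquad\nu=\nu_k,\qquad c=c_k,\qquad n=\nu+c=\dim Z_k,\qquad\beta=N^\nu A^{c-1}.
\]
Unless otherwise stated, models are models of $Z_k$, and degrees and slopes are taken with respect to $\beta$. We let $\widehat Z$ be the normalization of $Z_k$.
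\end{Not}

\subsection{Neutral classes}

\begin{Def}
A line bundle $B$ on a model is \emph{neutral} if it is nef and $B\cdot\beta=0$. A vector bundle is \emph{flat} if it has degree zero and becomes nef after a twist by a neutral line bundle. A model is \emph{neutral} if it carries a neutral line bundle that is ample over $Z_k$. A closed subset of $Z_k$ is \emph{thin} if $N$ has numerical dimension less than $\nu$ on each of its components.
\end{Def}

A prime divisor on a model has non zero degree exactly when it maps onto a divisor of $Z_k$ that is not thin.

\begin{Lemma}\label{neutral}\
\begin{enumerate}
\item A neutral line bundle has height zero. A product of $\nu+1$ neutral classes is numerically zero on every subvariety.
\item Flat bundles are semistable and their determinants have height zero. Their duals, tensor products, symmetric and exterior powers are flat.
\item A neutral model is finite over the complement of a thin set.
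\item An effective divisor $F$ on a smooth model that lies over a thin set has height zero.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $A'$ be ample on the model.

(1) Let $B$ be neutral. Since $A$ is nef and big, $BN^\nu A'^{c-1}=0$. Put $P=tN+\varepsilon A'$, with $\varepsilon\leq1\leq t$. Then
\[
P^n\geq t^\nu\varepsilon^cN^\nu A'^c,\qquad P^{n-1}B\leq Ct^{\nu-1}\varepsilon^c .
\]
By Siu's inequality \cite[Theorem 2.2.15]{Laz}, $P-B$ is big for some $t$ independent of $\varepsilon$. So $tN-B$ is pseudoeffective. Both claims follow, as $h(N)=0$ and $N^{\nu+1}A'^{c-1}=0$.

(2) Quotients of nef bundles are nef, and $E^*\otimes\det E=\bigwedge^{\operatorname{rk}E-1}E$. The claims follow from this and (1).

(3) Otherwise some subvariety $G$ of dimension $\nu+1$ would map onto a $\nu$-fold on which $N$ is big. For $B$ neutral and relatively ample we would get $BN^\nu G>0$, contrary to (1).

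(4) We may assume that $A'$ and $A'+F$ are very ample. Let $P=tN+A'$ and $q\geq1$. Counting the conditions for a section of $mP$ to vanish to order $mq$ along $F$ gives
\[
\operatorname{vol}(P-qF)\geq P^n-nq\,(P+qA')^{n-1}F\geq t^\nu N^\nu A'^c-O(t^{\nu-1}).
\]
So $P-qF$ is big for large $t$, and $q\,h(F)\leq h(A')$ for every $q$.
\end{proof}

Neutral models are stable under three operations, each of which provides a relatively ample flat line bundle: normalizing, taking the graph of a rational map to a Grassmann bundle whose tautological quotient is flat on the graph, and blowing up an ideal that is a quotient of a flat bundle. In the last case the ideal becomes a line bundle that is nef after a neutral twist and has degree at most zero, so it is indeed flat.

\subsection{Construction of the foliation}
Let $\cV$ be $\cV_k$, viewed as a subbundle of $V_k$ on a sufficiently high model.

\begin{Lemma}\label{V}
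The bundle $\cV$ has degree zero. If $\Delta\subset\widehat Z$ is a prime divisor whose image is not thin, then the sections of $\cV$ at the generic point of $\Delta$ are regular vector fields on $\widehat Z$.
\end{Lemma}

\begin{proof}
Since $\nu_{k+1}=\nu+r_k$, we have $M_{k+1}^{r_k+1}\cdot\beta=0$ on $\PP(\cV)$. This number is the degree of $\cV^*\otimes N$, hence of $\cV^*$.

Put $\Delta_k=\Delta$. Over the local ring of $\Delta_j$, the space $\cV_j$ extends to a subbundle of $V_j$. Let $\Delta_{j+1}$ be the special fiber of $\PP(\cV_j)$. These divisors define a discrete valuation ring $R\subset K$. On the image of $\Delta_j$ in $Z_j$, the class $L_j$ has numerical dimension at least $\nu+(j-k)r_k=\nu_j$.

On the other hand, $D_j$ is a linear combination of nef summands of $L_j$. So $L_j$ has numerical dimension less than $\nu_j$ on each component of $D_j\cap Z_j$. Thus the center of $R$ on $X_j$ is not in $D_j$ for $j>k$.

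Choose a local function $\zeta$ on $X_k$ such that $d\zeta$ generates $u_{k+1}$ at the center of $R$. It then generates every $u_j$, $j>k$, at the center. Hence the union $R'\subset R$ of the local rings of the $Z_j$ at the centers is stable under $\partial=d/d\zeta$.

We conclude with Seidenberg's argument. The Taylor morphism $\tau=\exp(s\partial):K\to K[[s]]$ maps $R'$ into the regular ring $R[[s]]$. Let $a\in\CC(Z_k)$ be integral over the local ring of $Z_k$ at the center. Then $\tau(a)$ is integral over $R[[s]]$ and lies in its fraction field, so $\partial a\in R$. This says that the linear form $da|_{\cV}$ has no pole along $\Delta$.
\end{proof}

\begin{Prop}\label{foliation}
There exist a neutral model $Z^*$ embedded in a smooth projective variety $W$, a smooth model $Z\to Z^*$, an effective divisor $F\subset Z$ lying over a thin set, and a flat subbundle $H\subset T_W|_Z$, with the following properties.
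\begin{enumerate}
\item The bundle $\Omega_W|_{Z^*}$ is nef after a neutral twist.
\item On $Z^\circ=Z\setminus F$, the bundle $H$ is an integrable subbundle of $T_Z$, and almost all $f$ are tangent to it.
\item Let $T$ be the saturation of the image of $T_Z$ in $T_W|_Z$. Then every non zero subsheaf of $T/H$ has negative degree.
\end{enumerate}
\end{Prop}

\begin{proof}
We build neutral models $Z^i\subset W^i$ satisfying (1), starting from $Z_k\subset X_k$. Define $T^i\subset T_{W^i}$ as in (3), on a smooth model above $Z^i$. By (1), its subsheaves have degree at most zero. Let $H^i$ be its largest subsheaf of degree zero. By Lemma \ref{V}, $H^i$ contains $\cV$ generically.

Let $p$ be the rank of $H^i$, let $W^{i+1}$ be the Grassmann bundle of $p$-planes in $T_{W^i}$, and let $Z^{i+1}$ be the graph of $H^i$. In the tautological sequence $0\to Q'\to\Omega_{W^i}\to Q\to0$, the bundle $Q$ is flat on $Z^{i+1}$. Moreover $Q'\otimes\det Q$ is a quotient of $\bigwedge^{p+1}\Omega_{W^i}$. So the relative cotangent bundle $Q'\otimes Q^*$ is nef on $Z^{i+1}$ after a neutral twist, and the induction continues.

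Over the codimension one points of $Z_k$, the $Z^i$ form an increasing sequence of partial normalizations. Hence for some $i$ the map $Z^{i+1}\to Z^i$ is an isomorphism over all these points. Put $Z^*=Z^i$, $W=W^i$ and $H=H^i$. Over these points $H^*$ is a locally free quotient of $\Omega_{Z^*}$. By Theorem \ref{lift}, the sections of $H$ are regular vector fields on $\widehat Z$ in codimension one.

By Lemma \ref{neutral}(3), the map $\widehat Z\dashrightarrow Z^{i+1}$ is a morphism over the complement of a thin set. On that open subset of $\widehat Z$, $H$ is a vector bundle, and its sections are regular vector fields by normality. They lift to the functorial resolution $Z^\circ$ of this open set. The composition $H\to T_{Z^\circ}\to T_W$ is injective on fibers, so $H$ is a subbundle of $T_{Z^\circ}$.

Take for $Z$ a smooth compactification of $Z^\circ$ by a divisor, dominating $Z^{i+1}$. Property (3) holds by the maximality of $H$. The Lie bracket defines a map $\bigwedge^2H\to T/H$ with poles along $F$. It vanishes by (3), because $F$ has degree zero and $\bigwedge^2H$ is flat.
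\end{proof}

\section{Growth of the Bott connection}\label{sec4}

The line bundle $\cP=K_Z\otimes\det H$ restricts on $Z^\circ$ to the determinant of the conormal bundle of $H$. There it carries Bott's connection along $H$, given by $\nabla_\xi e=\operatorname{Lie}_\xi e$. This section bounds $\nabla$ near $F$.

\subsection{Limits of differential operators along the leaves}
Fix large integers $a_1,\dots,a_{c-1}$ and let $\Pi=\bigoplus_iH^0(Z_k,a_iA)$. For a model $Z'$, the incidence variety
\[
\mathcal S(Z')=\{(z,\sigma)\in Z'\times\Pi:\sigma(z)=0\}
\]
is a vector bundle over $Z'$. Its generic fiber $S(Z')$ over $\Pi$ is a projective variety of dimension $\nu+1$ over $\CC(\Pi)$. If $c=1$, it is just $Z'$.

We choose the $a_i$ successively, applying Theorem \ref{langer} to the stable factors of $(T/H)^*$. Then, if $H\neq T$, the restriction of $(T/H)^*$ to $S(Z)$ has minimal slope $\mu>0$ with respect to $N^\nu$.

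\begin{Lemma}\label{vanishing}
Let $\varphi:E_1\to E_2$ be a morphism of flat bundles, of generic rank $b$, on a normal neutral model $Z'$. Assume that its minors of size $b$ generate an invertible ideal, and let $C$ be its cokernel.
\begin{enumerate}
\item If $G$ is an associated subvariety of $C$, then $\mathcal S(Z')|_G$ dominates $\Pi$.
\item If $J$ is a flat line bundle and $q>0$, then $H^0(S(Z'),C\otimes J\otimes A^{-q})=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The ideal of minors $\cO(-\Phi)$ is a quotient of $\bigwedge^bE_1\otimes\bigwedge^bE_2^*$, hence is flat. So $\Phi$ is a difference of neutral classes. By Lemma \ref{neutral}(1), neutral classes have numerical dimension less than $\nu$ on its components.

By Cramer's rule the image $I$ of $\varphi$ is locally free, and it is a subbundle outside $\Phi$. It is flat, being a quotient of $E_1$ and a subsheaf of $E_2$. Let $B$ be neutral with $A+B$ ample.

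(1) The sheaf $C$ has projective dimension at most one and $Z'$ is normal. So $G$ is $Z'$ or a component of $\Phi$. In the second case, $(A+B)^{n-1}G>0$ shows that the image of $G$ in $Z_k$ has dimension at least $c$. It therefore meets any $c-1$ ample divisors.

(2) Let $G$ be $S(Z')$ or a component of $\Phi|_{S(Z')}$. No neutral class is big on $G$. We claim that
\begin{equation}\label{nosection}
H^0(G,E\otimes A^{-q})=0\qquad\text{for $E$ flat and $q>0$.}
\end{equation}
Indeed, a non zero map $E^*|_G\to A^{-q}|_G$ would make $B'-qA$ pseudoeffective on $G$ for some neutral $B'$. Then $B'+qB$ would be big on $G$.

Now let $\sigma$ be a section as in (2), with local lifts $\sigma_U$ to $E_2\otimes J\otimes A^{-q}$. Wedging with $\det I$ gives a global section of $\bigwedge^{b+1}E_2\otimes\det I^*\otimes J\otimes A^{-q}$, which vanishes by \eqref{nosection}. So the $\sigma_U$ are sections of $I\otimes J\otimes A^{-q}$ with poles along $\Phi$, and their differences are regular.

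Suppose that $\sigma\neq0$. Let $a>0$ be the largest ratio between the pole order along a component of $\Phi|_{S(Z')}$ and the multiplicity of that component. Let $G$ attain it, and choose $m\geq1$ with $ma\in\mathbb Z$. By normality, the $\sigma_U^m$ are regular sections of $\Sym^mI\otimes J^m(ma\Phi)\otimes A^{-mq}$. Their restrictions to $G$ agree and are not zero. This contradicts \eqref{nosection}.
\end{proof}

Let $\cK\supset\CC$ be a field with a rank one valuation, trivial on $\CC$, and let $R$ be its valuation ring. Let $x\in Z(\cK)$ lie over the generic point of $Z$, and let $y=(y_i)$ be \'etale coordinates on $W$ near the center of $x$. For a differential operator $\Lambda$ at $x$ with coefficients in $\cK$, put
\[
\|\Lambda\|=\max_{|\alpha|\geq1}\big|\Lambda\big((y-y(x))^\alpha\big)\big| .
\]
We say that $\Lambda$ is \emph{along $H$} if it is a $\cK$-linear combination of products of vector fields tangent to $H$, evaluated at $x$.

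\begin{Prop}\label{limit}
Let $\eta\in T_xZ$ be a limit, for $\|\cdot\|$, of differential operators along $H$ of arbitrary orders. Then $\eta\in H_x$.
\end{Prop}

\begin{proof}
We may assume that $H\neq T$ and $\|\eta\|\leq1$.

\emph{Symmetric differentials.} Put $S=S(Z^*)$ and $\mathbf P=\operatorname{Proj}\Sym(\Omega_{Z^*}|_S)$, where $\Omega_{Z^*}$ is the sheaf of K\"ahler differentials. Choose a neutral $B$ such that $\xi=\cO_{\mathbf P}(1)+B$ is nef and $\xi+A$ is ample.

Let $G\subset\mathbf P$ be a subvariety that dominates $S$ with relative dimension $d$ and is not generically contained in $\PP(H)$. On a modification of $G$ there is a non zero map $(T/H)^*\to\cO_{\mathbf P}(1)$. Cut $G$ by $d$ general members of a multiple of $\xi+\varepsilon A$. The result is generically finite over $S$, and in characteristic zero generically finite pull-backs preserve semistability. Hence
\[
\xi\,(\xi+\varepsilon A)^dN^\nu\cdot G\geq\mu .
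\]
Letting $\varepsilon\to0$, we see that $\xi+N$ is big on $G$.

Apply Theorem \ref{nakamaye} to $\xi+N$ and $\xi+A$. We obtain $m,q>0$, a flat line bundle $J$ and sections
\[
\sigma_a\in H^0(S,\Sym^m\Omega_{Z^*}\otimes J\otimes A^{-q})
\]
whose common zeros over the generic point of $S$ lie in $H$.

Let $U\subset Z^*$ be an affine neighborhood of the center of $x$ that trivializes $J$, $A$ and $\mathcal S(Z^*)$. The ring of $S$ over $U$ is a localization of a polynomial ring $\cO(U)[v]$. Let $\omega\in\Omega_{Z^*}(U)$ vanish on $H$. By the Nullstellensatz, there are $l\geq1$ and a non zero $\gamma\in\cO(U)[v]$ such that $\gamma\omega^l$ lies in the ideal generated by the $\sigma_a$. Let $\gamma_0\in\cO(U)$ be a non zero coefficient of $\gamma$.

\emph{Jets of the leaves.} Let $\mathcal J_j$ be the bundle of $j$-jets, without constant term, of functions on $W$. On $Z^*$ it is nef after a neutral twist. On $Z^\circ$, restriction to the leaves defines a quotient algebra $\cB_j$ of $\mathcal J_j$, with graded pieces $\Sym^iH^*$ for $1\leq i\leq j$. So $\cB_j$ extends to a flat quotient of $\mathcal J_j$ on the corresponding graph.

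The sheaf $\cC_j=\cB_j/\cB_j^2$ is a quotient of $\Omega_W$. It is even a quotient of $\Omega_{Z^*}$, since the equations of $Z^*$ vanish on the leaves. Each $\Sym^i\cC_j$ is the cokernel of a morphism of flat bundles
\[
\cB_j\otimes\cB_j\otimes\Sym^{i-1}\cB_j\to\Sym^i\cB_j .
\]
Blow up the ideals of minors for $i=m$ and $i=l$, and normalize, so that Lemma \ref{vanishing} applies. By part (2) of that lemma, every $\sigma_a$ maps to zero in $\Sym^m\cC_j$. Hence $\gamma\omega^l$ maps to zero in $\Sym^l\cC_j$ over the generic point of $\Pi$. By part (1), it does so before localization. Therefore
\begin{equation}\label{kill}
\gamma_0\,\omega^l=0\quad\text{in }\Sym^l\cC_j\text{ over }U,
\end{equation}
where $\gamma_0$ and $l$ do not depend on $j$.

\emph{Conclusion.} Let $\varepsilon\in R$ be non zero, and let $\Lambda$ be an operator along $H$, of order $j$, with $\|\Lambda-\eta\|\leq|\varepsilon|$. The point $x$ gives an $R$-point of every model, and $\Lambda$ defines a linear form $\cB_j\otimes R\to R$. Modulo $\varepsilon$ this form equals $\eta$, so it factors through $\cC_j\otimes R$. By \eqref{kill}, $|\gamma_0(x)\,\omega(\eta)^l|\leq|\varepsilon|$. Since $\varepsilon$ is arbitrary and $\gamma_0(x)\neq0$, we get $\omega(\eta)=0$. This holds for every $\omega$ vanishing on $H$.
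\end{proof}

\subsection{A valuative bound}
If $\cK$ is monotone and $x\in Z(\cK)$, we write $Dx$ for the tangent vector $\varphi\mapsto D(\varphi(x))$.

\begin{Prop}\label{regular}
Let $\cK$ be a monotone field and let $x\in Z^\circ(\cK)$ satisfy $Dx\in H_x$. If $\theta$ is the connection form of $\nabla$ in an algebraic frame of $\cP$ near $x$, then $|\theta(Dx)|\leq1$.
\end{Prop}

\begin{proof}
A change of frame adds a logarithmic derivative to $\theta(Dx)$, so the frame is irrelevant. Suppose that $|\theta(Dx)|>1$. By Theorem \ref{scanlon} we may assume that $\cK=\Bbbk((t^{\mathbb R}))$. Let $R$ be its valuation ring.

\emph{Normalization.} On an affine neighborhood $U$ of $x$, choose \'etale coordinates $\zeta_1,\dots,\zeta_n$ such that $d\zeta_1,\dots,d\zeta_p$ is a frame of $H^*$. Let $\xi_1,\dots,\xi_p$ be the dual frame. The derivation
\[
\Theta=D+\sum_{a\leq p}D(\zeta_a(x))\,\xi_a
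\]
of $\cK\otimes_\CC\cO(U)$ preserves the ideal $\mathfrak m$ of $x$, and kills $\zeta_a-\zeta_a(x)$ for $a\leq p$.

In the basis $\zeta_i-\zeta_i(x)$ of $\mathfrak m/\mathfrak m^2$, the matrix of $\Theta$ has trace $\sum_aD(\zeta_a(x))\operatorname{div}\xi_a(x)$. This is $\theta(Dx)$ for the frame defined by the coordinates. A change of basis modifies the trace by a logarithmic derivative. So the trace has absolute value greater than $1$ in every basis.

Take a cyclic vector $e$ of $\mathfrak m/\mathfrak m^2$ \cite[Theorem 5.4.2]{Ked}, and write $\Theta^ne=\sum_ib_i\Theta^{n-i}e$. Let $\lambda$ be the power of $t$ with $|\lambda|=\max_i|b_i|^{1/i}>1$, and put $\delta=\Theta/\lambda$. In the basis $(\delta^ie)$, the matrix of $\delta$ has entries in $R$ and its reduction is not nilpotent.

Let $w=(w_1,\dots,w_n)$ be the linear combinations of the $\zeta_i-\zeta_i(x)$ that lift this basis. Expand functions as power series in $w$. Algebraic series converge, so after rescaling $w$ by a power of $t$ we have $\delta w_i\in R[[w]]$. Then $\delta$ preserves $R[[w]]$ and the ideal $(w)$. We may also assume that $\cO(U)\subset\cK\cdot R[[w]]$, and that the functions on an affine neighborhood of the center of $x$ in $W$, among them \'etale coordinates $y_i$, expand in $R[[w]]$.

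\emph{Jordan decomposition.} Put $R_m=R[[w]]/((w)^m,\lambda^{-m})$. Let $\mathcal E_m$ be the ring of additive endomorphisms of $R_m$ generated by $R$ and $\delta$. The element $\lambda^{-1}$ is central and nilpotent. Since $[\delta,a]=\lambda^{-1}Da$ for $a\in R$, the ring $\mathcal E_m/\lambda^{-1}\mathcal E_m$ is commutative.

The operator $\delta$ is $R$-linear on $R_m/\lambda^{-1}R_m$. Let $\tau\in\Bbbk$ run over the eigenvalues of its reduction modulo the maximal ideal of $R$. As the valuation has rank one, $\prod_\tau(\delta-\tau)$ is nilpotent on $R_m$. We get idempotents $e_\tau\in\mathcal E_m$ with sum $1$, such that $\delta-\tau$ is nilpotent on $e_\tau R_m$. They are central: $e_\tau\mathcal E_m(1-e_\tau)$ equals its own product by $\lambda^{-1}$, hence is zero, and likewise on the other side.

Thus $e_\tau R_m$ is an $R$-module, equal to the generalized kernel of $\delta-\tau$. By the Leibniz rule these modules form a grading of the ring $R_m$.

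Choose a $\mathbb Q$-linear map $\ell:\Bbbk\to\mathbb Q$ that does not vanish on some eigenvalue of the reduced linear part of $\delta$. The operators $\sum_\tau\ell(\tau)e_\tau$ are $R$-linear derivations, compatible as $m$ varies. Their limit is a derivation $s$ of $R[[w]]$. It is non zero, and it kills $\zeta_1,\dots,\zeta_p$. For every $m$, it agrees on $R_m$ with a polynomial $\Lambda_m$ in $\delta$ with coefficients in $R$.

\emph{The contradiction.} Substitute $w=t\,w^0$, with $w^0\in\Bbbk^n$. This defines a point $x'\in U(\cK)$ with the same center on $W$ as $x$, and a tangent vector $\eta=s(x')$. The field $\Bbbk$ has infinite transcendence degree over $\CC$. So we can choose $w^0$ such that $x'$ lies over the generic point of $Z$ and $\eta\neq0$.

Restricted to $\cO(U)$ and evaluated at $x'$, the operator $\Lambda_m$ is along $H$. Its value on $\prod_b(y_{i_b}-y_{i_b}(x'))$ is the value at $x'$ of the iterated commutator
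\[
[\cdots[[\Lambda_m,y_{i_1}],y_{i_2}]\cdots](1),
\]
and the same holds for $s$. Since $y_i\in R[[w]]$, we get $\|\Lambda_m-\eta\|\leq\max(|t|,|\lambda|^{-1})^m$. By Proposition \ref{limit}, $\eta\in H_{x'}$. But $\eta$ kills $\zeta_1,\dots,\zeta_p$, so $\eta=0$, a contradiction.
\end{proof}

\subsection{The bound along entire curves}
Fix smooth hermitian metrics on $\cP$ and $\cO(F)$, with $\|s_F\|\leq1$. For a curve $f$ tangent to $H$, put $\kappa=\|s_F\circ f\|$. Outside the zeros of $\kappa$, let $\vartheta\,dz$ be the difference between the pull-backs of $\nabla$ and of the Chern connection of $\cP$. We view the elements of $K$ as meromorphic functions of $z$.

\begin{Prop}\label{estimate}
There are a finite set $\Sigma\subset K^\times$ and integers $C,e\geq1$ such that, for almost all $f$, outside a discrete subset of $\CC$,
\[
|\vartheta|\leq C\sum_{\psi\in\Sigma}\frac{|\psi'|}{(|\psi|+\kappa^e)(1+|\psi|)} .
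\]
\end{Prop}

\begin{proof}
Suppose not. Then there is an ultrafilter on the pairs $(f,z)$, lying above the ultrafilter of curves, along which each element of $K^\times$ is finite and non zero, $\kappa\vartheta\neq0$, and
\begin{equation}\label{small}
\frac{|\psi'|}{(|\psi|+\kappa^e)(1+|\psi|)}=o(|\vartheta|)\qquad\text{for all }\psi\in K\text{ and }e\geq1 .
\end{equation}
The functions bounded along it form a valuation ring $R\subset K$. Let $v$ be the corresponding additive valuation.

On an affine neighborhood $U$ of its center in $Z$, choose an equation $\varphi$ of $F$ and a frame of $\cP$. The connection form of $\nabla$ is the restriction to $H$ of a regular $1$-form $\theta$ on $U\setminus F$. Applying \eqref{small} to coordinates gives $\|f'\|=o(|\vartheta|)$, so $\theta(f')\sim\vartheta$. In particular $\theta$ is not regular at the center, and $v(\varphi)>0$.

The formula $\delta\psi=\psi'/\theta(f')$ is invariant under reparametrization, so it defines a derivation of $K$. By \eqref{small},
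\[
v(\delta\psi)>\min\big(v(\psi),e\,v(\varphi)\big)\qquad\text{for all }\psi\in R\text{ and }e\geq1 .
\]
Hence $\delta$ preserves $R$ and the prime ideal $\mathfrak p=\bigcap_e\varphi^eR$. On the fraction field $\cK_0$ of $R/\mathfrak p$, it satisfies $v(\delta a)>v(a)$ for $a\neq0$. Since $\varphi\notin\mathfrak p$, we obtain a point $x\in Z^\circ(\cK_0)$ with $\delta x\in H_x$ and $\theta(\delta x)=1$.

Let $\Gamma$ be the value group of $\cK_0$. Adjoin a transcendental constant $\lambda$, and give it the value $(0,-1)$ in $\Gamma\oplus\mathbb Z$, ordered lexicographically. Then $\cK_0(\lambda)$ is monotone for $D=\lambda\delta$, and $|\theta(Dx)|=|\lambda|>1$. This contradicts Proposition \ref{regular}.
\end{proof}

\section{Degeneracy of entire curves}

\begin{Prop}\label{zero}
We have $h(K_Z)=0$.
\end{Prop}

\begin{proof}
Since $H$ is flat, $h(K_Z)=h(\cP)$. Take $\Sigma$ and $e$ from Proposition \ref{estimate}. Choose a smooth model of some $Z_j$, dominating $Z$, on which each $\psi\in\Sigma$ is a morphism to $\PP^1$ and each ideal $\cO(-\psi^*0)+\cO(-eF)$ is invertible. Write this ideal as $\cO(-F_\psi)$. As $0\leq F_\psi\leq eF$, Lemma \ref{neutral}(4) gives $h(F_\psi)=0$.

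Where $\psi$ is finite, write locally $\psi=\varphi u$, with $\varphi$ an equation of $F_\psi$ and $u$ regular. Then $|\psi|+\kappa^e$ is comparable to $|\varphi|$, and $|\psi'|/|\varphi|\leq|u'|+|u\varphi'/\varphi|$. Near the poles of $\psi$, the corresponding term of Proposition \ref{estimate} is $O(\|f'\|)$. Therefore
\begin{equation}\label{log}
|\vartheta|\leq C'\Big(\|f'\|+\sum_{\psi\in\Sigma}\big|\nabla\log\|s_{F_\psi}\circ f\|^2\big|\Big),
\end{equation}
where $\nabla$ now denotes the gradient in $z$ and $C'$ does not depend on $f$.

Locally, $\vartheta\,dz$ is the sum of a meromorphic form and a smooth one. By \eqref{log} its poles are simple, with residue at $a$ bounded by $2C'\sum_\psi\ord_af^*F_\psi$. Away from the poles, its differential is minus the curvature of $f^*\cP$. Stokes' formula thus gives
\[
|T_f(r,\cP)|\leq C''\Big(\int|\nabla\chi_r|\,|\vartheta|+\sum_{\psi\in\Sigma}\sum_a\chi_r(a)\ord_af^*F_\psi\Big).
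\]
By \eqref{log} and Lemma \ref{height}(2), we conclude that $h(\cP)=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Suppose that $Y$ is of general type and that its entire curves are Zariski dense, so that the previous constructions apply. Let $\mathcal F\subset\Omega_Z$ be the saturated subsheaf spanned by the differentials of functions on $Y$.

On a resolution $Y'$ of $Y$, the class $mK_{Y'}-A_X$ is effective for some $m\geq1$. The map $Z\dashrightarrow Y'$ is dominant and defined in codimension one. So $m\det\mathcal F-A_X$ is effective, and $h(\det\mathcal F)\geq1/m$.

The sheaf $(\Omega_Z/\mathcal F)\otimes N$ is generically generated by the nef bundle $\Omega_{X_k}\otimes N$. Its determinant is therefore pseudoeffective, and $h(\det(\Omega_Z/\mathcal F))\geq0$ because $h(N)=0$. Adding the two inequalities gives $h(K_Z)\geq1/m$, which contradicts Proposition \ref{zero}.
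\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Theorem \ref{T2}, the Zariski closure of an entire curve of $X$ is never of general type. So $X$ has no entire curve, and it is hyperbolic by Brody's theorem \cite{Bro}.
\end{proof}

Together with \cite{QT}, this proves Conjecture \ref{Lang} for every projective manifold with nef cotangent bundle.

\end{document}
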